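\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ass}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cG}{\mathcal G}
\newcommand{\bG}{\mathbf G}
\newcommand{\bW}{\boldsymbol{\mathcal G}}
\newcommand{\bS}{\boldsymbol\Sigma}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fM}{\mathfrak M}
\newcommand{\tp}{\intercal}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\cov}{Cov}

\begin{document}

\title[Nonequilibrium DMFT]{Exactness of Nonequilibrium Dynamical Mean-Field Theory for the Hubbard Model in High Dimensions}
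\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the real-time evolution of interacting fermions on lattices of large coordination number. We prove that it is described by nonequilibrium dynamical mean-field theory (DMFT), at every interaction strength and on every bounded time interval.
First, we show that the nonequilibrium DMFT equations, with the exact impurity solver, have a unique solution.
Second, we develop a site-wise cavity method for fermions and bound the error of DMFT, uniformly in the volume, for all local multi-time correlations and for the full two-point function. The Hamiltonian may be inhomogeneous and time dependent. The initial state may be any even product state, or a quasi-free state such as the Fermi sea.
Finally, on the $d$-dimensional hypercubic lattice we obtain convergence at rate $d^{-1/2}$ to the DMFT equations with Gaussian density of states.
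\end{abstract}

\maketitle

\section{Introduction and Main Results}

The Hubbard model in infinite dimensions was introduced by Metzner and Vollhardt~\cite{MV}. Electrons hop on $\mathbb Z^d$ with amplitude $(2d)^{-1/2}$ and interact when they share a site. With this scaling, the kinetic and interaction energies both stay of order one as $d\to\infty$. The self-energy is then expected to become local~\cite{MV,MH}, so that each site behaves as an impurity in a self-consistent Gaussian bath~\cite{GK}. The resulting dynamical mean-field theory is a standard method for strongly correlated electrons; see~\cite{GKKR}.

A basic question is how such a system evolves after it is driven far from equilibrium. Schmidt and Monien~\cite{SM} and Freericks, Turkowski and Zlati\'c~\cite{FTZ} formulated a nonequilibrium DMFT for this purpose. It has been applied to strong electric fields~\cite{FTZ}, to interaction quenches from the Fermi sea~\cite{EKW}, and to the melting of N\'eel order~\cite{BWMWE}; see the review~\cite{Aoki}. The theory rests on the claim that it becomes exact as $d\to\infty$. The existing derivations~\cite{Aoki,GBEK} count powers of $d$, term by term, in a diagrammatic or cumulant expansion. They do not bound the remainder. The usual majorants for such expansions involve the sum of the absolute hopping amplitudes at a site, which diverges like $\sqrt d$.

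To our knowledge, the claim has not been proved for the interacting Hubbard model, even for short times. The closest rigorous result is due to Farhat, P\'erice and Petrat~\cite{FPP}. They derive the large $d$ dynamics of the Bose--Hubbard model from nearly product states, with hopping of order $1/d$. In that scaling the limit is a one-site nonlinear Schr\"odinger equation, with no bath and no memory. For fermions, Canc\`es, Kirsch and Perrin-Roussel~\cite{CKP}, building on Lindsey~\cite{Lin}, prove that the equilibrium DMFT equations have a solution when the impurity problem is replaced by iterated perturbation theory. He~\cite{He} derives the related equilibrium Schwinger--Dyson equations of the SYK model, using the Gaussian disorder of that model.

In this paper we prove the claim. The results are as follows.
\begin{enumerate}
\item The nonequilibrium DMFT equations have exactly one solution on every time interval, and the self-consistency iteration converges to it; see Theorem~\ref{thm:unique}.
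\item On any lattice with a small parameter $\eps$, which plays the role of $d^{-1/2}$, this solution gives all local correlations up to $O(\eps)$. It also gives the nonlocal two-point function; see Theorem~\ref{thm:main}. We need no translation invariance, disorder or weak coupling.
\item In the translation invariant case, the dynamics converges as $d\to\infty$ to the solution of the usual equations with Gaussian density of states; see Theorem~\ref{thm:limit}.
\end{enumerate}

The plan of the proof resembles the species-wise cavity method of Dey and Wu~\cite{DW} for the multi-species Sherrington--Kirkpatrick model, which extends Talagrand's method~\cite{Tal}. They decouple one spin, compare its cavity field with a Gaussian by integration by parts, and control the error by overlap concentration. The covariances then satisfy a closed matrix-valued linear system of Lyapunov type, whether or not the interaction matrix is definite. These steps have analogues here, with every site as its own species. The overlap corresponds to a product of two linear responses, and the linear system to the Dyson equation.

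Several known ideas enter. Lemma~\ref{lem:LR} is a bound of Lieb--Robinson type~\cite{LR}, including double commutators as in~\cite{BP}. We deduce Gaussian behavior from small second derivatives, as in Chatterjee's second order Poincar\'e inequalities~\cite{Cha}, using the fermionic Ornstein--Uhlenbeck semigroup (see~\cite{CL}). A central limit theorem for independent anticommuting observables goes back to Hudson~\cite{Hud}.

\subsection{Lattice fermion model}\label{sec:model}
Fix a finite set of sites $V$, an even integer $m$, and a time $T>0$. Let $\fA$ be the matrix algebra generated by self-adjoint Majorana operators with
\[
\{\gamma_x^a,\gamma_y^b\}=\delta_{xy}\delta_{ab},\qquad x,y\in V,\quad 1\le a,b\le m.
\]
We regard $\gamma_x=(\gamma_x^a)_a$ as a column vector and call $a$ the flavor. An operator is \emph{homogeneous} if it is even or odd in the generators. Let $\fM$ be the algebra of one site, with generators $\gamma^1,\dots,\gamma^m$. If $\chi=(\chi^a)_a$ is any self-adjoint family with the same relations, $O[\chi]$ denotes the image of $O\in\fM$ under $\gamma^a\mapsto\chi^a$.

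The Hamiltonian is
\begin{equation}\label{eq:H}
H(t)=\frac i2\sum_{x,y}\gamma_x^\tp J_{xy}(t)\gamma_y+\sum_x h_x(t)[\gamma_x],\qquad 0\le t\le T.
\end{equation}
Here $J(t)$ is a real antisymmetric matrix with $m\times m$ blocks, and $h_x(t)\in\fM$ is even and self-adjoint. Both are piecewise continuous in $t$. We fix a number $B$ and a symmetric $V\times V$ matrix $P$ with nonnegative entries such that
\[
\|h_x(t)\|\le B,\qquad |J_{xy}(t)|\le BP_{xy}.
\]
Let $i\dot W=H(t)W$, $W(0)=1$. The Heisenberg operators are $\gamma_x(t)=W(t)^*\gamma_xW(t)$ and $O_x(t)=O[\gamma_x(t)]$.

The initial state $\omega$ is \emph{quasi-free}: its odd moments vanish, and its even moments are given by Wick's rule from the covariance
\[
C_{xy}=\omega(\gamma_x\gamma_y^\tp),\qquad 0\le C\le I,\quad C+C^\tp=I.
\]
General product states are covered by Remark~\ref{rem:product}.

\subsection{Nonequilibrium DMFT equations}\label{sec:dmft}
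We write the equations of~\cite{Aoki} in terms of retarded and greater components, absorbing the customary factors of $i$.

A \emph{Volterra operator} acts on vector functions on $[0,T]$ by
\[
(S\phi)(t)=\int S(t,ds)\phi(s)=S_0(t)\phi(t)+\int_0^tS_1(t,s)\phi(s)\,ds,
\]
where $S_0,S_1$ are bounded measurable matrix functions. It is \emph{strict} if $S_0=0$, and we then identify it with its kernel. For a bounded kernel $N$, we write $SNS^*$ for the kernel $\iint S(t,dr)N(r,r')S(s,dr')^*$.

A \emph{Green function} is a pair $\bG=(G^R,G^>)$ consisting of a strict Volterra operator and a bounded kernel. A \emph{self-energy} is a pair $\bS=(\Sigma^R,\Sigma^>)$ consisting of a Volterra operator and a bounded kernel. The solution of the Keldysh Dyson equation with bare function $\bG$ and self-energy $\bS$ is
\begin{equation}\label{eq:dyson}
\bG\star\bS:=\Big(DG^R,\ D\big(G^>+G^R\Sigma^>G^{R*}\big)D^*\Big),\qquad D=(1-G^R\Sigma^R)^{-1}.
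\end{equation}
The Neumann series for $D$ converges, since its $n$-th term has norm at most $(cT)^n/n!$ on bounded functions.

We call $\bG$ \emph{admissible} if $G^>$ is a continuous positive semidefinite kernel and
\[
2\re G^>(t,t)=I,\qquad G^R(t,s)=2\re G^>(t,s)\quad\text{for }s\le t.
\]
Real parts are taken entrywise. These conditions express the anticommutation relations. For example, let $G_0^R(t,s)$ be the orthogonal propagator of $\dot\phi=J(t)\phi$, and let $G_0^>(t,s)=G_0^R(t,0)\,C\,G_0^R(s,0)^\tp$. Then the free Green function $\bG_0$ is admissible.

Next we define the \emph{impurity model} with interaction $h(t)\in\fM$ and admissible $m\times m$ Weiss function $\bW=(\cG^R,\cG^>)$. Choose vectors $f^a(t)$ in a Hilbert space with $\la f^a(t),f^b(s)\ra=\cG^{>,ab}(t,s)$. On the fermionic Fock space put $\Phi(f)=\mathsf a(f)+\mathsf a^*(f)$ and $\chi^a(t)=\Phi(f^a(t))$. The vacuum is $\Omega$, and its expectation is $\la\cdot\ra_{\bW}$. For $O\in\fM$ set
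\begin{equation}\label{eq:imp}
O(t)=U(t)^*\,O[\chi(t)]\,U(t),\qquad i\dot U=h(t)[\chi(t)]\,U,\quad U(0)=1.
\end{equation}
Let $F^a(t)$ be this operator for $O=i[h(t),\gamma^a]$. Define the real Volterra operator
\begin{equation}\label{eq:R}
R^{ab}(t,ds)=\big\la\{F^a(t),\gamma^b(t)\}\big\ra_{\bW}\,\delta_t(ds)-\big\la\{F^a(t),F^b(s)\}\big\ra_{\bW}\,\mathbf 1_{s\le t}\,ds.
\end{equation}
With $E=(1+R\cG^R)^{-1}$, the \emph{impurity self-energy} $\bS[\bW]$ is
\begin{equation}\label{eq:sigma}
\Sigma^R=ER,\qquad \Sigma^>=E\big(\la FF^\tp\ra_{\bW}-R\,\cG^>R^*\big)E^*.
\end{equation}
Lemma~\ref{lem:sigma} confirms that $\bW\star\bS[\bW]$ is the Green function of the impurity. We write $\bS_x[\cdot]$ when $h=h_x$.

\begin{defn}
A family $(\bW_x)_{x\in V}$ of admissible Weiss functions solves the \emph{nonequilibrium DMFT equations} if
\begin{equation}\label{eq:dmft}
\bG:=\bG_0\star\bigoplus_{y\in V}\bS_y[\bW_y]\qquad\text{satisfies}\qquad \bG_{xx}=\bW_x\star\bS_x[\bW_x]\quad\text{for all }x.
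\end{equation}
\end{defn}

In words, the lattice self-energy is local and equals that of the impurity, and the local lattice Green function also equals that of the impurity.

\subsection{Statement of the main results}
The first result needs no assumption on the lattice.

\begin{thm}[Existence and uniqueness]\label{thm:unique}
The equations~\eqref{eq:dmft} have exactly one solution. From any admissible starting point, it is the uniform limit of the iterates of the map
\begin{equation}\label{eq:Psi}
\Psi\big((\bW_y)_y\big)_x=\Big(\bG_0\star\bigoplus_{y\ne x}\bS_y[\bW_y]\Big)_{xx}.
\end{equation}
\end{thm}

To express that the coordination number is large, let $Q_{xy}=|C_{xy}|$ and define
\[
K^\lambda=e^{\lambda P},\qquad L^\lambda=K^\lambda QK^\lambda .
\]

\begin{ass}\label{ass}
There are $\eps\in(0,1]$ and a function $M$ such that, for all $\lambda\ge0$ and all $x\neq y$,
\[
L^\lambda_{xx}\le M(\lambda),\qquad L^\lambda_{xy}\le\eps M(\lambda).
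\]
\end{ass}

The assumption does not bound $\|P\|$, which equals $\sqrt{2d}$ on the hypercubic lattice. It holds for the two standard lattices of DMFT.

\begin{prop}\label{prop:lattice}
Assumption~\ref{ass} holds with $\eps=d^{-1/2}$, and with $M$ depending only on $m$, in each of the following cases.
\begin{enumerate}
\item[(a)] $V=(\mathbb Z/\ell\mathbb Z)^d$ with $\ell\ge3$, $P$ is $(2d)^{-1/2}$ times the adjacency matrix, and $C$ is block diagonal.
\item[(b)] $V$ and $P$ are as in (a), $\ell$ is odd, and $Q$ is invariant under translations and signed permutations of the coordinates.
\item[(c)] $V$ is a tree with degrees at most $d$, $P$ is $d^{-1/2}$ times the adjacency matrix, and $C$ is block diagonal.
\end{enumerate}
\end{prop}

Case (b) asks for no decay of correlations, so it includes the Fermi sea. We can now state the main theorem.

\begin{thm}[Exactness of nonequilibrium DMFT]\label{thm:main}
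Suppose Assumption~\ref{ass} holds, and let $(\bW_x)$ and $\bG$ solve~\eqref{eq:dmft}. There are constants $c,\lambda$, depending only on $m,B,T,M$, with the following properties. All times below lie in $[0,T]$, and $O^1,O^2,\ldots\in\fM$ are homogeneous with norm at most one.
\begin{enumerate}
\item[(i)] For all $x\in V$ and $r\ge1$,
\[
\big|\omega\big(O^1_x(t_1)\cdots O^r_x(t_r)\big)-\big\la O^1(t_1)\cdots O^r(t_r)\big\ra_{\bW_x}\big|\le c^r\eps .
\]
\item[(ii)] For all $x,y\in V$,
\[
\big|\omega\big(\gamma_x(t)\gamma_y(s)^\tp\big)-G^>_{xy}(t,s)\big|\le c\,\eps\,L^\lambda_{xy}.
\]
\item[(iii)] If $X$ and $X'$ are products as in (i), with $r$ and $r'$ factors, at two different sites, then $|\omega(XX')-\omega(X)\omega(X')|\le c\,rr'\eps$.
\end{enumerate}
\end{thm}

The times in (i) need not be ordered. In (ii), the error for $x\ne y$ is $O(\eps^2)$, while the natural size of a nearest-neighbor entry is $\eps$. This extra factor is what determines the kinetic energy and the current.

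\begin{rem}\label{rem:product}
Every product of even one-site states is covered, whether or not it is quasi-free. Add $m$ auxiliary Majorana operators at each site. An even density matrix $\sum_jp_j|j\ra\la j|$ has eigenvectors of definite parity, so its purification $\sum_j\sqrt{p_j}\,|j\ra\otimes|j\ra$ has even parity. This vector is therefore obtained from the vacuum by $e^{-ih}$, for some even $h$ with $\|h\|\le\pi$. Start from the vacuum, run these one-site Hamiltonians for one unit of time with $J=0$, and then run~\eqref{eq:H}. Theorem~\ref{thm:main} applies to the enlarged system.
\end{rem}

Now take $V=(\mathbb Z/\ell\mathbb Z)^d$, $h_x=h$, and nearest-neighbor hopping
\[
J_{x,x+e_j}(t)=-J_{x+e_j,x}(t)^\tp=(2d)^{-1/2}\tau(t),\qquad j=1,\dots,d.
\]
For $k$ in the dual torus put $\kappa_k=(2d)^{-1/2}\sum_je^{ik_j}$, and suppose
\[
C_{xy}=\ell^{-d}\sum_ke^{ik\cdot(x-y)}\,\mathsf c(2\re\kappa_k).
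\]
Here $\mathsf c$ is a matrix function with finitely many discontinuities, $\mathsf c\ge0$ and $\mathsf c+\mathsf c^\tp=I$. The data $h,\tau,\mathsf c$ do not depend on $d$ or $\ell$.

For $\kappa\in\mathbb C$, let $G^R_\kappa(t,s)$ be the unitary propagator of $\dot\phi=(\kappa\tau-\bar\kappa\tau^\tp)\phi$. Let $G^>_\kappa(t,s)=G^R_\kappa(t,0)\,\mathsf c(2\re\kappa)\,G^R_\kappa(s,0)^*$. Let $\nu$ be the law on $\mathbb C$ with independent $N(0,1/4)$ real and imaginary parts. Finally, the momentum-resolved two-point function of the lattice model is $\widehat G_k(t,s)=\sum_xe^{-ik\cdot x}\omega(\gamma_x(t)\gamma_0(s)^\tp)$.

\begin{thm}[Limit of infinite dimensions]\label{thm:limit}
The equation
\begin{equation}\label{eq:inf}
\bW\star\bS[\bW]=\int\bG_\kappa\star\bS[\bW]\;\nu(d\kappa)
\end{equation}
has exactly one admissible solution $\bW$. Let $\ell\to\infty$ through odd integers, or through all integers if $\mathsf c$ is constant. Then, for observables as in Theorem~\ref{thm:main} and every polynomial $p$ in $\kappa,\bar\kappa$,
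\begin{gather*}
\limsup_{\ell}\big|\omega\big(O^1_0(t_1)\cdots O^r_0(t_r)\big)-\big\la O^1(t_1)\cdots O^r(t_r)\big\ra_{\bW}\big|\le \frac{c^r}{\sqrt d},\\
\limsup_{\ell}\Big|\ell^{-d}\sum_kp(\kappa_k)\widehat G_k(t,s)-\int p(\kappa)\big(\bG_\kappa\star\bS[\bW]\big)^>(t,s)\,\nu(d\kappa)\Big|\le\frac{c_p}{\sqrt d}.
\end{gather*}
The constants do not depend on $d$ or on the times in $[0,T]$.
\end{thm}

\begin{ex}
Take $m=4$ and $c_{x\sigma}=(\gamma_x^{\sigma,1}+i\gamma_x^{\sigma,2})/\sqrt2$ for $\sigma\in\{\uparrow,\downarrow\}$. The driven Hubbard Hamiltonian
\[
H(t)=-\frac1{\sqrt{2d}}\sum_{x,j,\sigma}\big(e^{i\varphi(t)}c^*_{x+e_j,\sigma}c_{x\sigma}+\mathrm{h.c.}\big)+\mathsf U(t)\sum_xn_{x\uparrow}n_{x\downarrow}
\]
has the required form. So does the free Fermi gas at any temperature, including zero. Theorem~\ref{thm:limit} thus covers interaction quenches and ramps of any strength and sign, as well as electric fields along the diagonal.
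\end{ex}

\begin{ex}
Take the same Hamiltonian with $\ell$ even, and start from the N\'eel state. Exchange $\uparrow$ and $\downarrow$ on the odd sublattice. The state becomes fully polarized, so $\mathsf c$ is constant. The hopping now flips the spin but remains translation invariant. Hence Theorem~\ref{thm:limit} gives the limiting staggered magnetization at every time.
\end{ex}

\subsection{Notations}\label{sec:notation}
\begin{enumerate}
\item $|\cdot|$ is the operator norm of a numerical matrix. From now on $[X,Y]$ is the graded commutator, which equals $\{X,Y\}$ when both operators are odd.
\item $\partial_u^aX=[\gamma_u^a,X]$ and $|X|_u=\max_a\|\partial_u^aX\|$. The $\partial_u^a$ are anticommuting odd derivations. We often omit flavors; sums containing $C_{uv}$ then include them.
\item $\cov(X,Y)=\omega(XY)-\omega(X)\omega(Y)$.
\item A superscript $A\subset V$, as in $O_x^A(t)$, refers to the \emph{cavity system} in which $h_w$ is set to zero for $w\in A$. The hopping and the initial state are unchanged.
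\item $c$ denotes a constant depending only on $m,B,T,M$. The letters $K$ and $L$ denote matrices $cK^\lambda$ and $cL^\lambda$ with such constants $c,\lambda$. All three may change at each occurrence. Since $Q_{xx}\ge1/2$, we have entrywise
\begin{equation}\label{eq:rules}
I,\ PK,\ KK\le K,\qquad K,\ KL,\ LK\le L,\qquad L_{xx}\le c,\qquad L_{xy}\le c\eps\ \ (x\ne y).
\end{equation}
\item A homogeneous operator $X$ is \emph{localized at $x$} if $\|X\|\le c$ and $|X|_z\le K_{xz}$ for all $z$.
\item $\|\bG\|_t$ is the supremum of the two kernels of $\bG$ over times at most $t$. For a self-energy, $\|\bS\|_t=\sup_{s\le t}\int|\Sigma^R(s,dr)|+\sup_{s,s'\le t}|\Sigma^>(s,s')|$.
\end{enumerate}

\subsection{Roadmap}
Section~\ref{sec:conc} shows that, once the interaction at $x$ is removed, linear responses almost commute with the observables at $x$ and are almost uncorrelated with them. Section~\ref{sec:imp} treats the impurity model and proves Theorem~\ref{thm:unique}. Section~\ref{sec:cavity} contains the cavity argument and the proof of Theorem~\ref{thm:main}. Proposition~\ref{prop:lattice} and Theorem~\ref{thm:limit} are proved in Section~\ref{sec:limit}. Open problems are collected in Section~\ref{sec:open}.

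\section{Concentration of the linear response}\label{sec:conc}
Let $F_x^{A,a}(t)$ be $O_x^A(t)$ with $O=i[h_x(t),\gamma^a]$ if $x\notin A$, and zero if $x\in A$. The Heisenberg equation reads
\begin{equation}\label{eq:eom}
\frac d{dt}\gamma_x^A(t)=\sum_yJ_{xy}(t)\gamma_y^A(t)+F_x^A(t).
\end{equation}
The hopping enters linearly. Second derivatives of $\gamma_x^A(t)$ are therefore created only at interacting sites, which is the content of part (b) below.

\begin{lem}\label{lem:LR}
Let $X\in\fA$ and $O\in\fM$ be homogeneous, with $\|O\|\le c$. For all $A\subset V$:
\begin{enumerate}
\item[(a)] $\|[X,O_y^A(t)]\|\le\sum_zK_{yz}|X|_z$. In particular, $O_y^A(t)$ is localized at $y$.
\item[(b)] If $y\notin A$, or if $O$ is a generator $\gamma^a$, then
\[
\|[X,\partial_vO_y^A(t)]\|\le\sum_{w\notin A}K_{yw}K_{wv}\sum_zK_{wz}|X|_z .
\]
\item[(c)] $\|O_y^{A\cup\{z\}}(t)-O_y^A(t)\|\le K_{yz}$.
\end{enumerate}
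\end{lem}

\begin{proof}
We use Gr\"onwall's inequality in the following form. If $b\ge0$ is a vector and a bounded nonnegative vector function satisfies $p(t)\le b+c\int_0^t(I+P)p(s)\,ds$ entrywise, then iteration gives
\begin{equation}\label{eq:gron}
p(t)\le e^{ct(I+P)}b\le Kb.
\end{equation}
Both $O_y^A(t)$ and $F_y^A(t)$ are polynomials of degree at most $m$, with bounded coefficients, in the components of $\gamma_y^A(t)$. These components have norm $2^{-1/2}$.

(a) Let $p_y(t)=\max_a\|[X,\gamma_y^{A,a}(t)]\|$. By the Leibniz rule, the commutators of $X$ with $F_y^A(t)$ and $O_y^A(t)$ have norm at most $cp_y(t)$. So~\eqref{eq:eom} gives~\eqref{eq:gron} with $b_z=|X|_z$. Taking $X=\gamma_z^a$ gives the last assertion.

(b) Let $q_y(t)$ be the maximum over flavors of $\|[X,\partial_v\gamma_y^A(t)]\|$. Then $q(0)=0$, since $\partial_v\gamma_y$ is a scalar. In a monomial, the two derivations act either on the same factor or on different factors. By (a),
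\[
\|[X,\partial_vO_w^A(t)]\|\le cq_w(t)+K_{wv}\sum_zK_{wz}|X|_z .
\]
This applies to $F_w^A(t)$, which vanishes for $w\in A$. Hence~\eqref{eq:gron} holds for $q$, with $b_w=\mathbf 1_{w\notin A}K_{wv}\sum_zK_{wz}|X|_z$. This proves (b) for generators. If $y\notin A$, use the last display once more with $w=y$. Its second term is bounded by the term $w=y$ of the claimed sum.

(c) Subtract the two equations~\eqref{eq:eom} and telescope the monomials. The norms of the differences satisfy~\eqref{eq:gron} with $b_y=c\delta_{yz}$.
\end{proof}

The next lemma is Gaussian integration by parts for nonlinear functions of fermions.

\begin{lem}\label{lem:cov}
There are parity-preserving linear contractions $\Pi_\rho$ of $\fA$, $0\le\rho\le1$, with $\Pi_1=\mathrm{id}$ and $\partial_u\Pi_\rho=\rho\,\Pi_\rho\partial_u$, such that for homogeneous $X,Y$,
\begin{equation}\label{eq:ibp}
\cov(X,Y)=\pm\int_0^1\sum_{u,v}C_{uv}\,\omega\big(\partial_uX\cdot\Pi_\rho\partial_vY\big)\,d\rho .
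\end{equation}
The sign is $+$ if $X$ is odd and $-$ if $X$ is even. The map $\Pi_\rho$ may instead be placed on $\partial_uX$. In particular,
\begin{equation}\label{eq:covbound}
|\cov(X,Y)|\le c\sum_{u,v}|X|_u\,Q_{uv}\,|Y|_v .
\end{equation}
\end{lem}

\begin{proof}
In this proof $u,v$ include the flavor. Choose vectors $e_u$ in a finite-dimensional Hilbert space $\mathfrak h$ with $\la e_u,e_v\ra=C_{uv}$. Represent $\gamma_u$ as $\Phi(e_u)$ on the Fock space over $\mathfrak h$. The representation is faithful because $\fA$ is a full matrix algebra, and $\omega$ is the vacuum state.

The operators $\Phi(\rho e_u\oplus\sqrt{1-\rho^2}\,e_u)$ on the Fock space over $\mathfrak h\oplus\mathfrak h$ satisfy the same relations as the $\gamma_u$. They define a representation $\pi_\rho$ of $\fA$. Let $\iota$ be the inclusion of Fock spaces induced by the first summand, and set $\Pi_\rho Y=\iota^*\pi_\rho(Y)\iota$. This map is a contraction and commutes with the adjoint.

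Expand $\pi_\rho$ of a monomial into fields of the two summands. The compression replaces each product of fields of the second summand by its vacuum expectation. So $\Pi_\rho$ maps $\fA$ to $\fA$ and preserves parity. The relation $\{\Phi(e_u\oplus0),\pi_\rho(\gamma_v)\}=\rho\delta_{uv}$ gives $\partial_u\Pi_\rho=\rho\Pi_\rho\partial_u$. Moreover, $\pi_\rho(Y)\Omega$ is the image of $Y\Omega$ under the second quantization of $e\mapsto\rho e\oplus\sqrt{1-\rho^2}\,e$. Hence $(\Pi_\rho Y)\Omega=\rho^{\mathcal N}Y\Omega$, where $\mathcal N$ is the number operator.

Let $(\phi_k)$ be an orthonormal basis of $\mathfrak h$ and $\mathsf a_k=\mathsf a(\phi_k)$. Then
\[
1-|\Omega\ra\la\Omega|=\int_0^1\sum_k\mathsf a_k^*\,\rho^{\mathcal N}\mathsf a_k\,d\rho,\qquad
\mathsf a_kY\Omega=[\mathsf a_k,Y]\Omega=\sum_v\la\phi_k,e_v\ra\,(\partial_vY)\Omega .
\]
The first identity is checked on each $n$-particle space. The second holds because two odd derivations that agree on generators are equal. Insert both into $\cov(X,Y)=\la X^*\Omega,(1-|\Omega\ra\la\Omega|)Y\Omega\ra$ and use $(\partial_uX^*)^*=\pm\partial_uX$. This gives~\eqref{eq:ibp}. The factor $\rho^{\mathcal N}$ is self-adjoint, so it can act on either side.
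\end{proof}

The following corollary takes the place of overlap concentration in~\cite{DW}. Fix $x\in V$. A \emph{cavity operator at $y$} is an odd operator $O_y^A(t)$ as in Lemma~\ref{lem:LR}(b), with $x\in A$. We also allow integrals of such operators against measures of total variation at most $c$. The case $y=x$ is allowed when $O$ is a generator.

\begin{cor}\label{cor:conc}
Let $X$ be localized at $x$. Let $Z,Z'$ be cavity operators at $y,y'$, possibly from different cavity systems. Put $\Gamma=\Pi_\rho\partial_uZ\cdot\Pi_{\rho'}\partial_vZ'$. Then
\begin{gather}
\|\partial_uZ\|\le K_{yu},\qquad\|[X,\partial_uZ]\|\le\eps K_{yu},\label{eq:commute}\\
|\cov(X,\Gamma)|+|\cov(\Gamma,X)|\le\eps K_{yu}K_{y'v}.\label{eq:decor}
\end{gather}
\end{cor}

\begin{proof}
The first bound is Lemma~\ref{lem:LR}(a). By Lemma~\ref{lem:LR}(b) and~\eqref{eq:rules}, the commutator is at most $\sum_{w\ne x}K_{yw}K_{wu}K_{wx}\le\eps K_{yu}$. The same lemma, with $\gamma_z$ in place of $X$, gives
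\[
\sum_zL_{xz}\,|\partial_uZ|_z\le\sum_{w\ne x}K_{yw}K_{wu}L_{xw}\le\eps K_{yu}.
\]
Since $\Pi_\rho$ increases neither $\|\cdot\|$ nor $|\cdot|_z$, the Leibniz rule yields $\sum_zL_{xz}|\Gamma|_z\le\eps K_{yu}K_{y'v}$. Now apply~\eqref{eq:covbound}, using $\sum_{z'}|X|_{z'}Q_{z'z}\le L_{xz}$ and the symmetry of $Q$.
\end{proof}

\section{The impurity model and uniqueness of the solution}\label{sec:imp}
We first show that an approximate Wick rule determines the impurity observables. Iterating the rule directly would lose a factorial, too much for the Dyson series to absorb. The proof avoids this by using that Gaussian fermionic moments are bounded by one.

\begin{lem}\label{lem:compare}
Let $\bW$ be admissible and $t\le T$. Let $\chi^a(s)$ be bounded self-adjoint operators, norm continuous in $s$, with $\{\chi^a(s),\chi^b(s)\}=\delta_{ab}$. Let $\omega'$ be a state in which their odd moments vanish. Suppose that, for all even $n\ge2$ and all $\chi_j=\chi^{a_j}(s_j)$ with $s_j\le t$,
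\begin{equation}\label{eq:defect}
\Big|\omega'(\chi_1\cdots\chi_n)-\sum_{j=2}^n(-1)^j\,\cG_{1j}\,\omega'(\chi_2\cdots\widehat{\chi_j}\cdots\chi_n)\Big|\le n^2\beta .
\end{equation}
Here $\cG_{ij}=\cG^{>,a_ia_j}(s_i,s_j)$, and the hat marks an omitted factor. Define $O(s)$ from $\chi$ by~\eqref{eq:imp}. Then, for $\|O^j\|\le1$ and $t_j\le t$,
\[
\big|\omega'\big(O^1(t_1)\cdots O^r(t_r)\big)-\big\la O^1(t_1)\cdots O^r(t_r)\big\ra_{\bW}\big|\le c^r\beta .
\]
\end{lem}

\begin{proof}
Fix $\chi_1,\dots,\chi_n$ and Grassmann variables $\theta_1,\dots,\theta_n$. For $S\subset\{1,\dots,n\}$, let $\chi_S$ and $\theta_S$ be the products in increasing order. Put
\[
\mu=\sum_S\omega'(\chi_S)\theta_S,\qquad q=\sum_{i<j}\cG_{ij}\theta_i\theta_j .
\]
The coefficients of $e^q$ are Pfaffians, namely the moments of the Gaussian field with covariance $\cG^>$. That field has norm less than one. So all coefficients of $e^{q}$, and hence of $e^{-q}$, have modulus at most one.

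Let $S\ne\emptyset$ and $i=\min S$, and set $\theta_j=0$ for $j\notin S$. The coefficient of $\theta_S$ in $\mu e^{-q}$ equals the coefficient of $\theta_{S\setminus\{i\}}$ in
\[
\frac{\partial}{\partial\theta_i}(\mu e^{-q})=\Big(\frac{\partial\mu}{\partial\theta_i}-\sum_{j>i}\cG_{ij}\theta_j\,\mu\Big)e^{-q}.
\]
For $S'\subset S\setminus\{i\}$, the coefficient of $\theta_{S'}$ in the bracket is zero if $|S'|$ is even. Otherwise it is the difference in~\eqref{eq:defect} for the word $\chi_{S'\cup\{i\}}$. So the coefficient of $\theta_S$ in $\mu e^{-q}$ is at most $2^{|S|}n^2\beta$. Now write $\mu-e^q=(\mu e^{-q}-1)e^q$ and take the top coefficient. This shows that $\omega'(\chi_1\cdots\chi_n)$ differs from the Gaussian moment by at most $3^nn^2\beta$.

Finally, expand the $2r$ unitaries in $O^1(t_1)\cdots O^r(t_r)$ in their norm convergent Dyson series. The terms of total order $k$ are words in $\chi$ of length at most $m(k+r)$. Their coefficients have total mass at most $c^r(cr)^k/k!$, and they are the same in both models. The bound on words is exponential in the length, so the sum over $k$ is at most $c^r\beta$.
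\end{proof}

Call a self-energy \emph{causal} if $\Sigma^R$ is real, $\Sigma^>$ is positive semidefinite, and $2\re\Sigma^>=-(\Sigma^R+\Sigma^{R*})$ as operators on $L^2[0,T]$.

\begin{lem}\label{lem:dyson}
The operation~\eqref{eq:dyson} has the following properties.
\begin{enumerate}
\item[(a)] $(\bG\star\bS)\star\bS'=\bG\star(\bS+\bS')$.
\item[(b)] If $\bS$ is supported on the diagonal block of $x$, then $(\bG\star\bS)_{xx}=\bG_{xx}\star\bS$.
\item[(c)] If $\bG$ is admissible and $\bS$ is causal, then $\bG\star\bS$ is admissible.
\item[(d)] With $c'$ depending only on $T$ and on a bound for the norms of the four arguments,
\[
\|\bG\star\bS-\bG'\star\bS'\|_t\le c'\|\bG-\bG'\|_t+c'\int_0^t\|\bS-\bS'\|_s\,ds .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Write $g=G^R$. Part (a) follows by substituting the identity
\[
(1-Dg\Sigma'^R)^{-1}D=(1-g\Sigma^R-g\Sigma'^R)^{-1}
\]
into~\eqref{eq:dyson}. For (b), the Neumann series shows that row $x$ of $D$ has just one nonzero block, $D_{xx}=(1-g_{xx}\Sigma^R)^{-1}$.

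For (c), positivity is clear. Since $D=1+g\Sigma^RD$, the new greater kernel is continuous, the kernel of $Dg$ is continuous on $\{s\le t\}$, and $(Dg)(t,t)=I$. As $D$ and $g$ are real, twice the real part of the new greater kernel is
\[
D\big(g+g^*-g(\Sigma^R+\Sigma^{R*})g^*\big)D^*=D\big(g(1-g\Sigma^R)^*+(1-g\Sigma^R)g^*\big)D^*=Dg+(Dg)^*.
\]
By continuity, this operator identity gives the required identity of kernels for all $s\le t$.

For (d), use $D-D'=D(g\Sigma^R-g'\Sigma'^R)D'$. The operator $g(\Sigma^R-\Sigma'^R)$ has norm at most $c'\int_0^t\|\bS-\bS'\|_s\,ds$ on bounded functions on $[0,t]$. The kernel $g(\Sigma^>-\Sigma'^>)g^*$ obeys the same bound, because
\begin{equation}\label{eq:max}
\int_0^t\!\int_0^t\phi(\max(s,s'))\,ds\,ds'\le2T\int_0^t\phi(s)\,ds\qquad\text{for }\phi\ge0 .
\end{equation}
The remaining differences are at most $c'\|\bG-\bG'\|_t$.
\end{proof}

For odd $O\in\fM$, define the \emph{response measure} of $O(t)$ as the operator-valued measure
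\begin{equation}\label{eq:Y}
Y^b[O(t)](ds)=\{O(t),\gamma^b(t)\}\,\delta_t(ds)-\{O(t),F^b(s)\}\,\mathbf 1_{s\le t}\,ds .
\end{equation}
Define the \emph{noise} and its response measure by
\begin{equation}\label{eq:eta}
\eta=F-\Sigma^R\gamma,\qquad Y[\eta(t)]=Y[F(t)]-\int\Sigma^R(t,ds)\,Y[\gamma(s)] .
\end{equation}
Part (b) of the next lemma is the property of the self-energy that drives the cavity argument: the noise has no linear response on average.

\begin{lem}\label{lem:sigma}
Let $\bW,\bW'$ be admissible, and let $\bS=\bS[\bW]$.
\begin{enumerate}
\item[(a)] $\bS$ is causal, $\Sigma^>=\la\eta\eta^\tp\ra_{\bW}$, and $\la\gamma\gamma^\tp\ra_{\bW}=(\bW\star\bS)^>$.
\item[(b)] The measure $\la Y[\eta(t)]\ra_{\bW}$ is zero.
\item[(c)] $\|\bS[\bW]\|_T\le c$ and $\|\bS[\bW]-\bS[\bW']\|_t\le c\|\bW-\bW'\|_t$, where $c$ depends only on $m,B,T$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $g=\cG^R$. Let $X$ be an odd operator whose anticommutators $\alpha_b(s)=\{X,\chi^b(s)\}$ are scalars. By the Leibniz rule, $[X,O[\chi(s)]]=\sum_b[\gamma^b,O][\chi(s)]\,\alpha_b(s)$ for homogeneous $O$. Applying this to $h(s)$ and integrating gives
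\begin{equation}\label{eq:Xt}
U(t)^*XU(t)=X+\sum_b\int_0^tF^b(s)\,\alpha_b(s)\,ds .
\end{equation}
Take the anticommutator with $O(t)$, for $O$ odd, and use the Leibniz rule again on the left side. We obtain the chain rule
\begin{equation}\label{eq:chain}
\{X,O(t)\}=\sum_b\int Y^b[O(t)](ds)\,\alpha_b(s).
\end{equation}

(a) Taking $X=\chi^a(t)$ in~\eqref{eq:Xt} gives $\gamma=\chi+gF$. Next take $X=\mathsf a(\phi)$ in~\eqref{eq:chain}, with $\phi$ arbitrary, and note that $\la Y[F(t)]\ra=R(t,\cdot)$. The vacuum expectation shows that the one-particle component of $F(t)\Omega$ is $(Rf)(t)$. Hence $(F-R\chi)\Omega$ is orthogonal to every $f^a(s)$, and its Gram kernel is $\la FF^\tp\ra-R\cG^>R^*$.

Since $1-\Sigma^Rg=E$, we have $\eta=E(F-R\chi)$. Therefore $\Sigma^>=\la\eta\eta^\tp\ra$ and $\la\eta\chi^\tp\ra=0$. Solving $\gamma=\chi+g(\Sigma^R\gamma+\eta)$ for $\gamma$ now gives $\la\gamma\gamma^\tp\ra=(\bW\star\bS)^>$.

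The instantaneous part $R_0^{ab}(t)$ is the expectation of $-i[\gamma^b,[\gamma^a,h(t)]]$ at time $t$, so it is antisymmetric. Thus $2\re\la FF^\tp\ra=-(R+R^*)$, and
\[
2\re\Sigma^>=-E\big(R+R^*+R(g+g^*)R^*\big)E^*=-E\big(R(1+Rg)^*+(1+Rg)R^*\big)E^*.
\]
The right side equals $-(\Sigma^R+\Sigma^{R*})$.

(b) For $s\le t$, equation~\eqref{eq:Xt} gives $\gamma(t)=U(s)^*\chi(t)U(s)+\int_s^tg(t,r)F(r)\,dr$. Take the anticommutator with $F(s)$ and use the antisymmetry of $R_0$:
\[
-\big\la\{\gamma(t),F(s)^\tp\}\big\ra=g(t,s)R_0(s)+\int_s^tg(t,r)R_1(r,s)\,dr=(gR)(t,s).
\]
So $\la Y[\gamma]\ra=1+gR$. Since $\Sigma^R=R(1+gR)^{-1}$, we get $\la Y[\eta]\ra=R-\Sigma^R(1+gR)=0$.

(c) The kernels of $\bW$, $R$ and $\la FF^\tp\ra$ are bounded in terms of $m$ and $B$, which gives the first bound. The Gaussian field of $\bW'$ satisfies~\eqref{eq:defect} with $\beta=\|\bW-\bW'\|_t$. By Lemma~\ref{lem:compare}, $R$ and $\la FF^\tp\ra$ on $[0,t]$ are Lipschitz in this norm. By the resolvent identity so is $E$, and hence so is~\eqref{eq:sigma}.
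\end{proof}

\subsection{Proof of Theorem~\ref{thm:unique}}
By Lemma~\ref{lem:dyson}(a,b), $\bG_{xx}=\Psi((\bW_y)_y)_x\star\bS_x[\bW_x]$. The operation $\star\,\bS_x$ has the inverse $\star\,(-\bS_x)$. So~\eqref{eq:dmft} holds if and only if $(\bW_x)$ is a fixed point of $\Psi$.

Admissible families form a nonempty, bounded and complete metric space under $\max_x\|\cdot\|_T$. By Lemmas~\ref{lem:sigma}(a) and~\ref{lem:dyson}(c), $\Psi$ maps this space to itself. Lemmas~\ref{lem:sigma}(c) and~\ref{lem:dyson}(d) give
\begin{equation}\label{eq:contract}
\|\Psi(\bW)-\Psi(\bW')\|_t\le c'\int_0^t\|\bW-\bW'\|_s\,ds,
\end{equation}
where the norms include a maximum over sites and $c'$ is finite. Hence $\Psi^n$ has Lipschitz constant at most $(c'T)^n/n!$. The contraction principle completes the proof.\qed

\section{Cavity solution}\label{sec:cavity}
From now on Assumption~\ref{ass} holds, $(\bW_x)$ is the solution of~\eqref{eq:dmft}, and $\bS_x=\bS_x[\bW_x]$.

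Let $x\notin A$. The \emph{cavity field} of $x$ in the system $A$ is $\chi(t)=\gamma_x^{A\cup\{x\}}(t)$. In the interaction picture with respect to the system $A\cup\{x\}$, we have exactly
\begin{equation}\label{eq:picture}
O_x^A(t)=U(t)^*\,O[\chi(t)]\,U(t),\qquad i\dot U=h_x(t)[\chi(t)]\,U,\quad U(0)=1.
\end{equation}
This is~\eqref{eq:imp}, except that $\chi$ is not Gaussian. We will show that it is nearly Gaussian, and that its covariance is nearly $\cG_x^>$. The quantity to be controlled is
\[
\delta(t)=\eps+\max_x\sup_{s,s'\le t}\Big|\omega\big(\gamma_x^{\{x\}}(s)\,\gamma_x^{\{x\}}(s')^\tp\big)-\cG_x^>(s,s')\Big| .
\]

\begin{lem}\label{lem:wick}
Let $n$ be even, and let $\chi_1,\dots,\chi_n$ be components of the cavity field at arbitrary times. Put $X_j=\chi_2\cdots\widehat{\chi_j}\cdots\chi_n$. Then
\[
\Big|\omega(\chi_1\cdots\chi_n)-\sum_{j=2}^n(-1)^j\,\omega(\chi_1\chi_j)\,\omega(X_j)\Big|\le cn^2\eps .
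\]
\end{lem}

\begin{proof}
Each $\chi_j$ is both localized at $x$ and a cavity operator at $x$. Also $X_j/n$ is localized at $x$. By~\eqref{eq:ibp},
\[
\omega(\chi_1\cdots\chi_n)=\int_0^1\sum_{u,v}C_{uv}\,\omega\big(\Pi_\rho\partial_u\chi_1\cdot\partial_v(\chi_2\cdots\chi_n)\big)\,d\rho .
\]
Apply the Leibniz rule, and move each $\partial_v\chi_j$ to the left using~\eqref{eq:commute}. In operator norm,
\[
\partial_v(\chi_2\cdots\chi_n)=\sum_{j=2}^n(-1)^j(\partial_v\chi_j)X_j+O(n^2\eps K_{xv}).
\]
By~\eqref{eq:decor},
\[
\omega\big(\Pi_\rho\partial_u\chi_1\cdot\partial_v\chi_j\cdot X_j\big)=\omega\big(\Pi_\rho\partial_u\chi_1\cdot\partial_v\chi_j\big)\,\omega(X_j)+O(n\eps K_{xu}K_{xv}).
\]
Multiply by $C_{uv}$, sum, and integrate over $\rho$. By~\eqref{eq:ibp}, the main term becomes $\omega(\chi_1\chi_j)\omega(X_j)$. The total error is at most $n^2\eps(KQK)_{xx}\le cn^2\eps$.
\end{proof}

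\begin{cor}\label{cor:local}
Let $|A|\le2$ and $x\notin A$. For $\|O^j\|\le1$ and $t_1,\dots,t_r\le t$,
\[
\big|\omega\big(O^{1,A}_x(t_1)\cdots O^{r,A}_x(t_r)\big)-\big\la O^1(t_1)\cdots O^r(t_r)\big\ra_{\bW_x}\big|\le c^r\delta(t).
\]
\end{cor}

\begin{proof}
By Lemma~\ref{lem:LR}(c), $\|\gamma_x^{A\cup\{x\}}(s)-\gamma_x^{\{x\}}(s)\|\le c\eps$. So the covariance of the cavity field is within $c\delta(t)$ of $\cG_x^>$ on $[0,t]^2$. By Lemma~\ref{lem:wick}, condition~\eqref{eq:defect} holds with $\beta=c\delta(t)$. Now apply Lemma~\ref{lem:compare} to~\eqref{eq:picture}.
\end{proof}

To bound $\delta$, we define the noise of the lattice system using the DMFT self-energy:
\[
\eta_x^A=F_x^A-\Sigma_x^R\,\gamma_x^A\quad(x\notin A),\qquad \eta_x^A=0\quad(x\in A).
\]
Its components are odd and self-adjoint. Define $Y[O_x^A(t)]$ and $Y[\eta_x^A(t)]$ by~\eqref{eq:Y} and~\eqref{eq:eta}, with the operators at $x$ of the system $A$ in place of the impurity operators.

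\begin{lem}\label{lem:chain}
Let $|A|\le2$ and $x\notin A$, and let $\chi$ be the cavity field. Then, in operator norm,
\begin{equation}\label{eq:chain2}
\partial_u\eta_x^A(t)=\sum_b\int Y^b[\eta_x^A(t)](ds)\;\partial_u\chi^b(s)+O(\eps K_{xu}).
\end{equation}
Moreover, the measure $\omega(Y[\eta_x^A(t)])$ has total variation at most $c\delta(t)$.
\end{lem}

\begin{proof}
We repeat the derivation of~\eqref{eq:chain} with $X=\gamma_u$. Now $\alpha_b(s)=\partial_u\chi^b(s)$ is an even operator instead of a scalar. By~\eqref{eq:commute}, it commutes with any operator localized at $x$ up to an error $\eps K_{xu}$. The operators $\chi(s)$, $O_x^A(t)$ and $F_x^A(s)$ are localized at $x$ by Lemma~\ref{lem:LR}(a). So is $U(t)$, since Duhamel's formula gives $|U(t)|_z\le\int_0^t|h_x(s)[\chi(s)]|_z\,ds$.

Move $\alpha_b(s)$ to the right through at most $m$ factors of $\chi(s)$, and then through $U(s)$. For odd $O$ this gives
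\begin{align*}
U(t)^*\gamma_uU(t)&=\gamma_u+\sum_b\int_0^tF_x^{A,b}(s)\,\alpha_b(s)\,ds+O(\eps K_{xu}),\\
\{U(t)^*\gamma_uU(t),O_x^A(t)\}&=\sum_b\{O_x^A(t),\gamma_x^{A,b}(t)\}\,\alpha_b(t)+O(\eps K_{xu}).
\end{align*}
Take the anticommutator of the first line with $O_x^A(t)$, move $\alpha_b(s)$ past $O_x^A(t)$, and compare with the second line. This proves~\eqref{eq:chain2} with $O_x^A(t)$ in place of $\eta_x^A(t)$. The statement for $\eta_x^A(t)$ follows by linearity and Lemma~\ref{lem:sigma}(c).

The atom and the density in~\eqref{eq:Y} are sums of products of two observables at $x$, at times at most $t$. By Corollary~\ref{cor:local}, $\omega(Y[\eta_x^A(t)])$ is within $c\delta(t)$ of its impurity value in total variation. That value is zero by Lemma~\ref{lem:sigma}(b).
\end{proof}

The next proposition says that the noises at different sites are almost orthogonal. The bound $L_{xy}$ would follow at once from~\eqref{eq:covbound}, but it is of order one after summation over sites. We need the additional factor $\delta$.

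\begin{prop}\label{prop:noise}
Let $|A|\le1$, $x,y\notin A$, and $z\in V$. Then
\begin{align}
\big|\omega\big(\eta_x^A(t)\,\gamma_z^\tp\big)\big|&\le\delta(t)\,L_{xz},\label{eq:noise1}\\
\big|\omega\big(\eta_x^A(t)\,\eta_y^A(s)^\tp\big)-\mathbf 1_{x=y}\,\Sigma_x^>(t,s)\big|&\le\delta(\max(t,s))\,L_{xy}.\label{eq:noise2}
\end{align}
\end{prop}

\begin{proof}
Let $|A'|\le2$ and $x\notin A'$, and let $Z$ be a cavity operator at a site $z$, relative to $x$. We claim that
\begin{equation}\label{eq:key}
\big|\omega\big(\eta_x^{A'}(t)\,Z\big)\big|\le\delta(t)\,L_{xz}.
\end{equation}
Let $\chi$ be the cavity field of $x$ in the system $A'$, and put $\Gamma_b(s)=\partial_u\chi^b(s)\cdot\Pi_\rho\partial_vZ$. Then $\|\Gamma_b(s)\|\le K_{xu}K_{zv}$. The measure $Y=Y[\eta_x^{A'}(t)]$ is a superposition, of bounded total mass, of operators localized at $x$. By~\eqref{eq:chain2} and then~\eqref{eq:decor},
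\begin{align*}
\omega\big(\partial_u\eta_x^{A'}(t)\cdot\Pi_\rho\partial_vZ\big)
&=\sum_b\int\omega\big(Y^b(ds)\,\Gamma_b(s)\big)+O(\eps K_{xu}K_{zv})\\
&=\sum_b\int\omega\big(Y^b(ds)\big)\,\omega\big(\Gamma_b(s)\big)+O(\eps K_{xu}K_{zv}).
\end{align*}
By Lemma~\ref{lem:chain} and $\eps\le\delta(t)$, this is at most $\delta(t)K_{xu}K_{zv}$. Inserting the bound into~\eqref{eq:ibp} proves~\eqref{eq:key}.

The operator $\gamma_z=\gamma_z^{\{x\}}(0)$ is a cavity operator, so~\eqref{eq:noise1} follows. For $x=y$, the bound~\eqref{eq:noise2} follows from Corollary~\ref{cor:local} and Lemma~\ref{lem:sigma}(a,c).

Let $x\ne y$. Fix flavors and abbreviate
\[
\xi=\eta_x^A(t),\quad \xi'=\eta_x^{A\cup\{y\}}(t),\qquad \zeta=\eta_y^A(s),\quad \zeta'=\eta_y^{A\cup\{x\}}(s).
\]
We have the identity
\[
\omega(\xi\zeta)=\omega(\xi\zeta')-\omega(\xi'\zeta')+\overline{\omega(\zeta\xi')}+\omega\big((\xi-\xi')(\zeta-\zeta')\big).
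\]
The operator $\zeta'$ is a cavity operator at $y$ relative to $x$. So~\eqref{eq:key}, with $A'=A$ and $A'=A\cup\{y\}$, bounds the first two terms by $\delta(t)L_{xy}$. Exchanging $x$ and $y$ bounds the third by $\delta(s)L_{xy}$. By Lemma~\ref{lem:LR}(c), the last term is at most $(K_{xy})^2\le\eps L_{xy}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Let $|A|\le1$. Put $\bS^A=\bigoplus_{y\notin A}\bS_y$ and $\bG^A=\bG_0\star\bS^A$, and let $g$ be the retarded part of $\bG^A$. By the definition of the noise,~\eqref{eq:eom} is the linear equation
\[
\dot\gamma^A=J\gamma^A+\Sigma^{A,R}\gamma^A+\eta^A .
\]
The kernel $g(\cdot,s)$ solves the homogeneous equation for $t\ge s$, with $g(s,s)=I$ and $g(t,s)=0$ for $t<s$. Therefore
\begin{equation}\label{eq:langevin}
\gamma^A(t)=g(t,0)\,\gamma+\int_0^tg(t,r)\,\eta^A(r)\,dr .
\end{equation}
The operator $\Sigma^{A,R}$ is block diagonal with bounded blocks. Applying~\eqref{eq:gron} to $p_x(t)=\sup_{r\le t}|g_{xy}(r,s)|$ gives $|g_{xy}(t,s)|\le K_{xy}$.

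On the other hand, definition~\eqref{eq:dyson} says that
\[
G^{A,>}(s,s')=g(s,0)\,C\,g(s',0)^\tp+\int_0^s\!\!\int_0^{s'}g(s,r)\,\Sigma^{A,>}(r,r')\,g(s',r')^\tp\,dr'\,dr .
\]
Compute the two-point function from~\eqref{eq:langevin} and subtract this expression. The terms containing $C$ cancel. The two mixed terms are bounded by~\eqref{eq:noise1}, and the remaining term by~\eqref{eq:noise2} and~\eqref{eq:max}. Since $KLK\le L$, we obtain for $s,s'\le t$
\begin{equation}\label{eq:close}
\big|\omega\big(\gamma_x^A(s)\,\gamma_y^A(s')^\tp\big)-G^{A,>}_{xy}(s,s')\big|\le L_{xy}\int_0^t\delta(r)\,dr .
\end{equation}

Take $A=\{x\}$ and $y=x$. The fixed point equation for~\eqref{eq:Psi} says that $\bG^{\{x\}}_{xx}=\bW_x$. Hence~\eqref{eq:close} gives
\[
\delta(t)\le\eps+c\int_0^t\delta(r)\,dr ,
\]
and Gr\"onwall's inequality yields $\delta(T)\le c\eps$.

Part (i) now follows from Corollary~\ref{cor:local}, and part (ii) from~\eqref{eq:close}, both with $A=\emptyset$. For (iii), let $x\ne y$ be the two sites. The Leibniz rule gives $|X|_u\le rK_{xu}$ and $|X'|_v\le r'K_{yv}$. By~\eqref{eq:covbound}, $|\cov(X,X')|\le rr'L_{xy}\le c\,rr'\eps$.\qed

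\section{The limit of infinite dimensions}\label{sec:limit}

\subsection{Proof of Proposition~\ref{prop:lattice}}
On the torus, $K^\lambda$ is the $d$-fold tensor power of $e^{\alpha\mathsf A}$, where $\mathsf A$ is the adjacency matrix of the $\ell$-cycle and $\alpha=\lambda(2d)^{-1/2}$. There are $2^n$ walks of length $n$ from a given point, and no closed walk of length one. So the diagonal entries of $e^{\alpha\mathsf A}$ are at most $e^{2\alpha}-2\alpha\le e^{4\alpha^2}$. If $4\alpha\le1$, an entry at distance $j\ge1$ is at most $\sum_{n\ge j}(2\alpha)^n/n!\le(4\alpha)^j$. In all cases $K^\lambda_{xy}\le K^\lambda_{00}$, since $K^\lambda$ is positive definite with constant diagonal. Thus
\begin{equation}\label{eq:torus}
K^\lambda_{xy}\le e^{2\lambda^2}\min\big(1,\lambda\sqrt{8/d}\big)^{\operatorname{dist}(x,y)} .
\end{equation}
If $C$ is block diagonal, then $L^\lambda\le K^{2\lambda}$ entrywise. This proves (a).

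In case (b), convolutions commute, so $L^\lambda=K^{2\lambda}Q$. Also $\sum_uQ_{u0}^2\le\operatorname{Tr}(C^2)_{00}\le m$. By the Cauchy--Schwarz inequality, for every $S\subset V$,
\begin{equation}\label{eq:orbit}
\sum_{w\in S}L^\lambda_{w0}\le\Big(m\sum_{w,w'\in S}K^{4\lambda}_{ww'}\Big)^{1/2}.
\end{equation}
The choice $S=\{0\}$ gives the diagonal bound.

Let $w\ne0$, with coordinates in $[-\frac{\ell-1}2,\frac{\ell-1}2]$, of which $j$ are nonzero. Its orbit under signed permutations has at least $2^j\binom dj\ge2d$ points. Two adjacent points of the orbit can differ only by the sign of one coordinate. So the points with an even number of negative coordinates, which form half of the orbit, are pairwise nonadjacent. Let $S$ consist of $d$ of them. By symmetry, the left side of~\eqref{eq:orbit} is $d\,L^\lambda_{w0}$. By~\eqref{eq:torus}, the double sum on the right is at most $e^{32\lambda^2}(1+128\lambda^2)\,d$. This proves (b).

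In case (c), $\|P\|\le2$, so $K^\lambda_{xx}\le e^{2\lambda}$. For $x\ne y$, delete an edge that separates $x$ from $y$. This changes $P$ by a matrix of norm $d^{-1/2}$ and makes the $(x,y)$ entry of the exponential vanish. Duhamel's formula gives $K^\lambda_{xy}\le\lambda e^{2\lambda}d^{-1/2}$, and again $L^\lambda\le K^{2\lambda}$.\qed

\subsection{Proof of Theorem~\ref{thm:limit}}
For a probability measure $\mu$ on $\mathbb C$, define
\[
\Psi_\mu(\bW)=\Big(\int\bG_\kappa\star\bS[\bW]\;\mu(d\kappa)\Big)\star\big(-\bS[\bW]\big).
\]
By Lemma~\ref{lem:dyson}(a), equation~\eqref{eq:inf} is equivalent to $\Psi_\nu(\bW)=\bW$. Since $\|\bG_\kappa\|_T\le1$, Lemmas~\ref{lem:dyson}(d) and~\ref{lem:sigma}(c) show that $\Psi_\mu$ satisfies~\eqref{eq:contract} with a constant independent of $\mu$.

Let $\nu_{d,\ell}$ be the law of $\kappa_k$ for $k$ uniform on the dual torus. By the Fourier transform, $\Psi_{\nu_{d,\ell}}$ is the restriction of the map~\eqref{eq:Psi} to families that do not depend on the site. Hence it preserves admissibility. By Theorem~\ref{thm:unique}, the solution of~\eqref{eq:dmft} is its fixed point $\bW_{d,\ell}$.

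Let $\nu_d$ be the law of $\kappa_k$ for $k$ uniform on $[0,2\pi)^d$. We use the following consequence of~\cite[Theorem~19.5]{BR}. Consider normalized sums of $d$ bounded, centered i.i.d.\ random vectors with nondegenerate covariance, and suppose that some convolution power of their law is absolutely continuous. Then, for every $j$, the total variation distance to the Gaussian limit, weighted by $1+|\kappa|^j$, is $O(d^{-1/2})$. Since $e^{ik_1}+e^{ik_2}$ has a density,
\[
\int(1+|\kappa|^j)\,|\nu_d-\nu|(d\kappa)\le c_j\,d^{-1/2}.
\]
Under $\nu_d$ the variable $\re\kappa$ has no atoms. So $\kappa\mapsto\bG_\kappa$ is continuous in $\|\cdot\|_T$ at $\nu_d$-almost every point. Round $k$ down to the dual torus and use dominated convergence. For every admissible $\bW$ and every polynomial $p$, this gives
\begin{equation}\label{eq:dos}
\limsup_{\ell\to\infty}\Big\|\int p(\kappa)\;\bG_\kappa\star\bS[\bW]\;(\nu_{d,\ell}-\nu)(d\kappa)\Big\|_T\le c_p\,d^{-1/2}.
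\end{equation}

With $p=1$, we see that $\Psi_\nu(\bW)$ is a uniform limit of admissible functions, so it is admissible. As in the proof of Theorem~\ref{thm:unique}, $\Psi_\nu$ then has a unique admissible fixed point $\bW$. By~\eqref{eq:contract},
\[
\|\bW_{d,\ell}-\bW\|_t\le\|\Psi_{\nu_{d,\ell}}(\bW)-\Psi_\nu(\bW)\|_T+c\int_0^t\|\bW_{d,\ell}-\bW\|_s\,ds .
\]
Gr\"onwall's inequality and~\eqref{eq:dos} yield
\begin{equation}\label{eq:weiss}
\limsup_{\ell\to\infty}\|\bW_{d,\ell}-\bW\|_T\le c\,d^{-1/2}.
\end{equation}
Proposition~\ref{prop:lattice} allows us to use Theorem~\ref{thm:main} with $\eps=d^{-1/2}$. The first estimate follows from Theorem~\ref{thm:main}(i), Lemma~\ref{lem:compare} and~\eqref{eq:weiss}.

For the second estimate, it suffices to take $p=\kappa^j\bar\kappa^{j'}$. Counting walks gives
\[
\Big|\ell^{-d}\sum_kp(\kappa_k)e^{-ik\cdot x}\Big|\le(P^{j+j'})_{0x}.
\]
By Theorem~\ref{thm:main}(ii), replacing $\widehat G_k$ by $(\bG_{\kappa_k}\star\bS[\bW_{d,\ell}])^>$ therefore costs at most $\eps(P^{j+j'}L)_{00}\le c_p\eps$. By~\eqref{eq:torus}, the moments of $\nu_{d,\ell}$ are bounded uniformly in $d$ and $\ell$. So~\eqref{eq:weiss}, with Lemmas~\ref{lem:dyson}(d) and~\ref{lem:sigma}(c), lets us replace $\bW_{d,\ell}$ by $\bW$ at a cost $c_pd^{-1/2}$. Finally,~\eqref{eq:dos} replaces $\nu_{d,\ell}$ by $\nu$.\qed

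\section{Discussions and Further Questions}\label{sec:open}
We end with some problems that our argument leaves open.

\begin{itemize}
\item Power counting predicts that the first correction to local observables on $\mathbb Z^d$ has order $1/d$. We prove the bound $d^{-1/2}$. The loss comes from estimating errors in operator norm. A sharper bound seems to require expanding the covariance to higher order.

\item Our constants grow quickly with $T$. For which time scales $T=T(d)$ does DMFT remain valid? An unstable symmetric solution should amplify small fluctuations exponentially, so we do not expect a general result beyond times of order $\log d$.

\item Theorem~\ref{thm:limit} reduces the question of thermalization in infinite dimensions to the long-time behavior of the single equation~\eqref{eq:inf}. Numerical work such as~\cite{EKW} indicates thermalization after suitable quenches. Can this be proved?

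\item The initial state enters through Lemma~\ref{lem:cov}. Our results therefore cover states that can be prepared in bounded time, by a Hamiltonian of the form~\eqref{eq:H}, from a quasi-free state satisfying Assumption~\ref{ass}. They do not cover quenches from general interacting Gibbs states.

\item Assumption~\ref{ass} involves the absolute values of the hopping amplitudes. It fails for the complete graph with independent random hopping, where the operator norm of $J$ is bounded only because of cancellations. Is there a version of Lemma~\ref{lem:LR} that keeps these cancellations?
\end{itemize}

\end{document}
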